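\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=2.5cm,right=2.5cm,bottom=3cm,top=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{corr}{Corollary}[section]
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Singularities of the K\"ahler-Ricci flow]{Finite time singularities of the K\"ahler-Ricci flow are determined by the germ of the contraction}
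\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finite time singularity of the K\"ahler-Ricci flow on a compact K\"ahler manifold determines a holomorphic contraction. We show that if fibres of two such contractions have biholomorphic neighborhoods, then the two flows are uniformly equivalent near these fibres up to the singular time. The manifolds and the initial metrics are arbitrary, the volume may collapse, and the singularity may be of Type II. Thus the blow-up rate of the curvature and the local bi-Lipschitz class of the limit space are invariants of the complex structure near the fibre. The proof rests on a \L ojasiewicz type inequality for Perelman's entropy near shrinking solitons which may be both singular and noncompact.
\end{abstract}
\maketitle

\section{Introduction}

Hamilton's Ricci flow \cite{H} preserves the K\"ahler condition, and its singularities on a K\"ahler manifold are expected to perform the contractions of the minimal model program \cite{ST}. Let $X$ be a compact K\"ahler manifold of dimension $n\ge2$ and let
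\begin{equation}\label{KRF}
\frac{\partial\omega}{\partial t}=-\ric(\omega),\qquad t\in[0,T),
\end{equation}
be a solution with finite singular time $T$. We rescale so that $T=1$. By a theorem of Hacon and Xie \cite[Theorem 1.4]{HX}, the class $\lim_{t\to T}[\omega(t)]$ is the pull-back of a K\"ahler class under a holomorphic map $\varpi:X\to Y$ with connected fibres onto a normal K\"ahler space. We call $\varpi$ the {\em contraction} of the flow. The singularity is of Type I if $(T-t)|Rm|$ is bounded, and of Type II otherwise.

The first example is $\cp^n$ blown up at one point, with $\varpi$ the blow-down of the exceptional divisor $E$. Feldman, Ilmanen and Knopf \cite{FIK} constructed a shrinking soliton on the blow-up of $\mathbb C^n$ and predicted that it models this singularity. Their prediction was confirmed for symmetric metrics.

\begin{theorem}[Song \cite{So}, Guo--Song \cite{GS}]\label{GStheorem}
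If a $U(n)$-invariant solution of \eqref{KRF} on the blow-up of $\cp^n$ contracts $E$ and has positive limiting volume, then it is of Type I, and its parabolic blow-up limits along $E$ are the FIK soliton on the blow-up of $\mathbb C^n$.
\end{theorem}

Much has since been proved without symmetry. On surfaces all finite time singularities are of Type I \cite{CHM,CCHZ,XZ2}. In higher dimensions the blow-down of a point is studied under a Type I hypothesis in \cite{XZ1}; see also \cite{CHL}. Jian and Song \cite{JS1,JS2}, building on \cite{JST}, proved in general that the scalar curvature is $O((T-t)^{-1})$ and that the flow converges to a metric space homeomorphic to $Y$. Hallgren and Zhang \cite{HZ} showed that the tangent flows are algebraic. It is conjectured that these depend only on the germ of $\varpi$ along a fibre; see \cite{SZ} and \cite[Conjecture 1.3]{JS2}.

Tangent flows only see the scale $\sqrt{T-t}$. Type II singularities do occur \cite{LTZ}, and their curvature concentrates at smaller scales. One may therefore ask whether the whole singularity, at every scale, is independent of the initial metric and of the rest of the manifold. For long time solutions, independence of the singularity type from the initial metric is proved in \cite{WZ} by comparison with a solution of bounded normalized curvature. No such comparison solution is available at a Type II singularity. Our main result answers the question up to bounded distortion.

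\begin{theorem}\label{main}
Let $(X,\omega(t))$ and $(X',\omega'(t))$ be solutions of \eqref{KRF} on compact K\"ahler manifolds, with the same singular time $T$ and with contractions $\varpi$ and $\varpi'$. Let $F$ be a biholomorphism from a neighborhood of a fibre $\varpi^{-1}(y)$ onto a neighborhood of a fibre $\varpi'^{-1}(y')$ which maps the first fibre onto the second. Then there are a neighborhood $U$ of $\varpi^{-1}(y)$ and a constant $C$ such that
$$C^{-1}\omega(t)\le F^*\omega'(t)\le C\omega(t)\qquad\text{on }U\times[0,T).$$
In particular, two solutions on $X$ with the same contraction are uniformly equivalent on $X\times[0,T)$.
\end{theorem}

Recall that the curvature radius at $(x,t)$ is the largest $r\le\sqrt t$ such that $|Rm|\le r^{-2}$ on $B_{g(t)}(x,r)\times[t-r^2,t]$.

\begin{corr}\label{maincor}
\begin{enumerate}[label=(\arabic*)]
\item In Theorem \ref{main}, the ratio of the curvature radii of the two flows is bounded above and below near the fibres. So one flow is of Type I there if and only if the other is. The two limit spaces at time $T$ are bi-Lipschitz near $y$ and $y'$.
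\item Suppose that $\varpi$ is, over a neighborhood of $y$, a holomorphic fibre bundle over a manifold with Fano fibre $X_y$. Let $\omega_y(t)$ be any solution on $X_y$ which shrinks to a point at time $T$. Then near the fibre $\omega(t)$ is uniformly equivalent to the product of $\omega_y(t)$ and a Euclidean metric.
\item If $\varpi$ is the blow-up of a point of a K\"ahler manifold, then the conclusion of Theorem \ref{GStheorem} holds with no assumption of symmetry.
\end{enumerate}
\end{corr}

The derivative of a family of solutions is locally $\ddbar v$, where $v$ solves the heat equation. The heart of the paper is the following estimate, which holds although the curvature may blow up faster than $(T-t)^{-1}$.

\begin{theorem}\label{linear}
For every solution of \eqref{KRF} there is a constant $C$ such that, if $(\partial_t-\Delta)v=0$ on $X\times[t_1,t_0]$ with $0\le t_1<t_0<T$, then
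$$|\ddbar v|_{\omega(t_0)}\le\frac{C}{t_0-t_1}\sup_X|v(\cdot,t_1)|.$$
\end{theorem}

At most dyadic scales the flow is close to a shrinking soliton. On a soliton the Killing potentials give solutions of the heat equation whose complex Hessian neither grows nor decays; compare \cite{HS,CS} for cones. The distance $\delta_j$ from a soliton at the $j$-th scale therefore accumulates, and Perelman's monotonicity only gives $\sum\delta_j^2<\infty$. Our strategy has three steps. (1) We compare the entropy with an algebraic weighted volume and deduce that $\sum\delta_j^p<\infty$ for every $p>1$. (2) We show that the only error linear in $\delta_j$ comes from the $J$-invariant part of the soliton defect, and that this part is summable. (3) We localize by infinitely many very small surgeries on the K\"ahler potential.

Several ideas are borrowed. Measuring $d^cv$ modulo closed forms against the conjugate heat kernel is due to Jian and Song \cite{JS1}. The peak sections, the three annulus lemma and the countability argument follow Donaldson and Sun \cite{DS}. The relation between entropy and weighted volume goes back to \cite{TZZZ,DSz,SZ}, and the convexity in Lemma \ref{upper} to Berman \cite{Be}. For Einstein metrics near a cone with smooth cross section, a \L ojasiewicz inequality was proved by Colding and Minicozzi \cite{CM}.

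Section \ref{sec2} collects the known results that we use, and Section \ref{sec3} contains integral estimates. In Section \ref{sec4} we compare entropy and weighted volume, and in Section \ref{sec5} we complete step (1). Theorem \ref{linear} is proved in Section \ref{sec6}, and Theorem \ref{main} in Section \ref{sec7}. Constants $c,C>0$ may change from line to line. We write $a\lesssim b$ for $a\le Cb$.

\section{Preliminaries}\label{sec2}

\subsection{Controlled flows}
We write $\Delta=\tr_\omega\ddbar$, $R=\tr_\omega\ric$ and $\Box=\partial_t-\Delta$. The Riemannian metric $g$ is scaled so that $\Delta_g=\Delta$ and $\partial_tg=-2\ric(g)$. Fix a contraction $\varpi:X\to Y$ and the pull-back $\theta$ of a K\"ahler form on $Y$.

\begin{defn}
A K\"ahler-Ricci flow on $X\times[a,t_0]$, where $0\le a<t_0<T$, is {\em $A$-controlled} if $[\omega(t)]-2\pi(T-t)c_1(X)$ is pulled back from $Y$ and, for all $t$ and all functions $\phi$,
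$$\omega\ge A^{-1}\theta,\qquad |R|\le\frac{A}{T-t},\qquad \|\phi\|^2_{L^{2n/(n-1)}}\le A\int_X\Big(|\nabla\phi|^2+\frac{\phi^2}{T-t}\Big).$$
\end{defn}

By \cite[Theorem 1.1, Proposition 2.1]{JS1} and \cite[Section 2]{JS2}, a solution of \eqref{KRF} is $A$-controlled on every $[0,t_0]$, with $A$ independent of $t_0$. In Sections \ref{sec2}--\ref{sec6} all flows are $A$-controlled for a fixed $A$.

\subsection{Entropy}
Fix $x_0\in X$ and let $\nu$ be the conjugate heat kernel measure based at $(x_0,t_0)$. We divide time into two {\em regimes}. In the first, $T-t\ge2(T-t_0)$ and we put $\tau=T-t$. In the second, $T-t\le2(T-t_0)$ and we put $\tau=t_0-t$. In each regime we use the time $s=-\log\tau$. Unless the time $t$ appears, all geometric quantities refer to the normalized metric $\omega(t)/\tau$, again denoted by $\omega$. Thus $|R|\le A$. We write $d_s$ for the distance from $x_0$, $B_s(r)=\{d_s<r\}$, and
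$$dV=\frac{\omega^n}{(2\pi)^nn!},\quad d\nu=e^{-f}dV,\quad \dv_f=e^f\dv e^{-f},\quad \Delta_f=\dv_f\nabla,\quad \cL=\partial_s-\Delta-1.$$
The norm $\|\cdot\|_p$ is that of $L^p(\nu)$ at a given time. Set
$$S=\ric+\nabla^2f-\tfrac12g,\qquad w=2\Delta f-|\nabla f|^2+R+f-2n,\qquad \cW=\int w\,d\nu,$$
and let $S^+$ and $S^-$ be the $J$-invariant and anti-invariant parts of $S$. By Perelman \cite{P}, $\cW$ is bounded, $w\le C$, and
\begin{equation}\label{perelman}
\cL f=-w-n,\qquad \dv_fS=\tfrac12dw,\qquad \frac{d}{ds}\int\phi w\,d\nu=2\int\phi|S|^2d\nu\quad\text{if }\partial_s\phi=\Delta\phi.
\end{equation}
The Nash entropy $\mathcal N=\int f\,d\nu-n$ satisfies $\frac{d}{d\tau}(\tau\mathcal N)=\cW$. Hence
\begin{equation}\label{nash}
\cW(s)+n\le\int f\,d\nu+Ce^{-\ell}\qquad\text{if $[s,s+\ell]$ lies in one regime.}
\end{equation}
The following facts are known under a bound for the scalar curvature and the Sobolev constant; see \cite{BZ,Ha,JS2} for the first two, \cite{HN} and \cite[Theorem 12.1]{B2} for the third, and \cite{B1} and \cite[Proposition 6.2]{B3} for the last.
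\begin{enumerate}[label=(F\arabic*)]
\item $d_{s'}\le e^{-(s-s')/2}d_s+C$ for $s'\le s$, and $d_s\le C(d_{s'}+1)$ for $|s-s'|\le1$. Moreover $cd_s^2-C\le f\le Cd_s^2+C$.
\item Unit balls have volume between $c$ and $C$. On parabolic balls of bounded size there are cutoff functions with bounded gradient and time derivative, and subsolutions of the heat equation satisfy the mean value inequality.
\item The measure $\nu$ satisfies a uniform Poincar\'e inequality. The heat flow is a contraction of $L^p(\nu)$, and for $1<p<p'$ it is a contraction from $L^p(\nu)$ to $L^{p'}(\nu)$ after a time $M(p,p')$.
\item $\int_s^{s+1}\!\int|S|^2e^{cf}d\nu\le C$. The set where the curvature radius is less than $\rho$ has $\nu$-measure at most $C\rho$.
\end{enumerate}

\subsection{Models}
Consider a sequence of flows, base points and times $s$ in one regime. We usually omit the index of the sequence and pass to subsequences freely. Call the sequence {\em self-similar} if the oscillation of $\cW$ tends to $0$ on intervals centered at $s$ whose lengths tend to $\infty$. By \cite{B1,B3,Ha} it then converges, in the pointed Gromov-Hausdorff sense and smoothly off a set of Minkowski codimension four, to a singular K\"ahler-Ricci shrinker $(Z,\omega,f)$ with entropy $\cW(Z)=\lim\cW(s)$. We call $Z$ a {\em model}. On $X$ and on $Z$ let $\xi=g^{i\bar j}f_{\bar j}\partial_i$.

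\begin{theorem}[{\cite[Theorems A, B, C]{HZ}}]\label{HZtheorem}
A model $Z$ is a simply connected normal quasi-projective variety with log terminal singularities. Its smooth locus $Z_{reg}$ is the metric regular set, and $\omega$ has bounded local potentials. The torus generated by $J\nabla f$ and its complexification act on $Z$. There is an equivariant projective morphism with connected fibres from $Z$ to a normal affine cone, such that $-K_Z$ is relatively ample and $\xi$ has positive weights on the nonconstant homogeneous functions.
\end{theorem}

A holomorphic section $\sigma$ of $-kK$ over $Z_{reg}$, $k\ge0$, has {\em weight} $\lambda$ if $L_\xi\sigma=\lambda\sigma$. Such sections are algebraic and locally bounded. They span a space $\cR^k$, and those of weight less than $\lambda$ span a finite dimensional space $\cR^k_{<\lambda}$. Since $R$ is bounded, $|\nabla f|^2\ge f-C$. So, for large $b$, a holomorphic $L^2$ section on $\{f<b\}$ is an orthogonal sum of homogeneous ones, each of which extends to $Z$ along the flow of $\nabla f$.

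We also have $H^1(Z_{reg},\mathbb R)=0$. Indeed, a resolution of $Z$ has $b_1=0$, because $Z$ is simply connected with rational singularities. Removing the exceptional divisors does not change $b_1$, since their classes are independent by the negativity lemma.

\subsection{Potentials and lifts}
A {\em Ricci potential} is a local function $u$ with $\ddbar u=\omega-\ric$ and $\cL u=-n$. In the time $t$, the function $P=\tau u$ satisfies
\begin{equation}\label{potential}
\ddbar P=\omega(t)-\tau\ric,\qquad \partial_tP=-\tau R,\qquad \Box P=-n.
\end{equation}
So a potential at one time extends to all times, with $|\partial_tP|\le A$. We give $-kK$ the metric and connection induced by $\omega$.

\begin{lemma}\label{lifts}
Let a self-similar sequence converge to $Z$, and let $r\ge1$. Far enough along the sequence:
\begin{enumerate}[label=(\arabic*)]
\item there is a Ricci potential on $B_s(r)$ with $|u|+|\nabla u|\le C_r$;
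\item every element of $\cR^k$ is a limit of holomorphic sections on $B_s(r)$, called its {\em lifts}, with bounded norms and gradients;
\item $B_s(r)$ lies in a weakly pseudoconvex domain contained in $B_s(C_r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first derive interior estimates. Rescale the flow by a constant so that $\tau=1$ at time $s$. Consider a line bundle with a metric $h(t)$ whose curvature $\Theta$ is $O(1+|\ric|)$, and for which $\partial_t\log h$ is bounded and $\partial_t\log h+\tr\Theta$ is a bounded function of $t$ alone. A holomorphic section satisfies
$$\Box|\sigma|^2\le-|\nabla\sigma|^2+C|\sigma|^2,\qquad \Box|\nabla\sigma|^2\le-c|\nabla^2\sigma|^2+C(1+|\ric|)|\nabla\sigma|^2.$$
Since $R$ is bounded and $\Box R=2|\ric|^2$, the function $\phi=(R+C)^{-\eps}|\nabla\sigma|^2$ satisfies $\Box\phi\le C\phi$ for small $\eps$. By (F2), $|\sigma|$ and $|\nabla\sigma|$ are bounded locally by the $L^2$ norm of $\sigma$.

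Since $\omega(t)\ge A^{-1}\theta$ and $\tau\to0$, balls of fixed normalized radius lie in the preimage $U$ of a contractible Stein open set of $Y$. On $U$ we can write $\omega(t)-(T-t)\ric=\ddbar P_0$. So $\omega-\ric$ is the curvature of a metric on $L=-\kappa K_U$, where $\kappa=0$ in the first regime and $\kappa=(T-t_0)/\tau\to\infty$ in the second. In the second regime we change $s$ by $o(1)$ so that $\kappa$ is an integer, eventually divisible by any given integer. The interior estimates apply to $L$ and to $-K$.

After its metric is multiplied by $e^f$, the bundle $L$ has curvature $-S^+$. It therefore converges to a flat bundle on $Z_{reg}$. The Chern class of the limit is torsion and divisible by every integer, so it vanishes. As $H^1(Z_{reg},\mathbb R)=0$, the limit is trivial. Now $(k+1)(L-K)$ has curvature $(k+1)\omega$, so H\"ormander's estimate on $U$ applies to $(k+1)L-kK$. Given $\sigma\in\cR^k$, cut it off near the singular set and near infinity, transplant it, and correct it as in \cite{DS}. We obtain holomorphic sections of $(k+1)L-kK$ converging to $\sigma$. For $\sigma=1$ we get sections $\sigma_0$ of $L$ with $|\sigma_0|^2\to e^{-f}$, uniformly on bounded sets by the gradient estimate. Then $u=-\log|\sigma_0|^2$ proves (1), and division by $\sigma_0^{k+1}$ proves (2). For (3), take a sublevel set of $\sum|z_a|^2$, where the $z_a$ lift generators of $\cR^0$.
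\end{proof}

\begin{corr}\label{typeIpot}
For $r\ge1$ there is $C_r$ such that, if $T-a\ge C_r(T-t)$, then any ball $B_{g(t)}(x,r\sqrt{T-t})$ lies in a weakly pseudoconvex domain of diameter at most $C_r\sqrt{T-t}$, on which \eqref{potential} with $\tau=T-t$ has a solution satisfying $|P|+|\nabla P|^2\le C_r(T-t)$.
\end{corr}
\begin{proof}
Take $(x,t)$ as base point. By compactness, (1) and (3) of Lemma \ref{lifts} hold with uniform constants whenever $\cW$ oscillates little enough on a long enough interval around $s$. Since $\cW$ is monotone and bounded, such an $s$ exists at bounded distance from the end of the first regime. Pass to the time $t$ by \eqref{potential}, (F1) and (F2).
\end{proof}

From now on we consider only times $t$ which are {\em late} in this sense, for a fixed large $r$.

\section{A priori estimates}\label{sec3}

\subsection{Integral estimates}
\begin{lemma}\label{hardy}
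For every function $G$ and every $p<\infty$,
\begin{equation}\label{hardyeq}
\int(|\ric|^2+|\nabla f|^2)G^2d\nu\le C\int(|\nabla G|^2+G^2)d\nu,
\end{equation}
$$\|\nabla f\|_p\le C_p,\qquad \int_s^{s+1}\!\!\int(|\ric|^2+|\nabla^2f|^2)(1+|\nabla f|)^pd\nu\le C_p.$$
\end{lemma}
\begin{proof}
By Corollary \ref{typeIpot}, on each unit ball $\ric=\kappa\omega-\ddbar u$ with $0\le\kappa\le1$ and $|\nabla u|+|\Delta u|\le C$. If $G$ is supported there, two integrations by parts give
$$\int G^2|\partial\bar\partial u|^2dV\le\int G^2(\Delta u)^2dV+C\int|G||\nabla G|(1+|\partial\bar\partial u|)dV.$$
A partition of unity yields $\int|\ric|^2G^2dV\lesssim\int(|\nabla G|^2+G^2)dV$ for all $G$. Next,
$$\int|\nabla f|^2G^2d\nu=\int(G^2\Delta f+2G\langle\nabla G,\nabla f\rangle)d\nu,$$
and $\Delta f\le\frac12|\nabla f|^2+C$ because $w\le C$. This bounds the second term of \eqref{hardyeq}. The first follows on replacing $G$ by $Ge^{-f/2}$.

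Put $Q=1+|\nabla f|^2$. Bochner's formula gives
$$(-\partial_s-\Delta+2\nabla f\cdot\nabla)Q=-2|\nabla^2f|^2-4\ric(\nabla f,\nabla f)+|\nabla f|^2+2\langle\nabla R,\nabla f\rangle.$$
Multiply by $Q^{p-1}$ and integrate the last term by parts. Applying \eqref{hardyeq} to $G=Q^{p/2}$, we find
$$-\frac d{ds}\int Q^pd\nu\le-c\int(Q^{p-1}|\nabla^2f|^2+Q^{p+1})d\nu+C.$$
Thus $y=\int Q^pd\nu$ satisfies $-y'\le C-cy^{1+1/p}$, which bounds $y$. The remaining estimates follow by integration and \eqref{hardyeq}.
\end{proof}

\begin{lemma}\label{elliptic}
For $p<\infty$ there is $p'$ such that, if $\Delta_f\rho=F$, $\int\rho\,d\nu=0$ and $\|F\|_{p'}\le1$, then
$$\|\rho\|_p+\|\nabla\rho\|_p+\|(1+\rho^2)\nabla^2\rho\|_2\le C_p.$$
\end{lemma}
\begin{proof}
Testing the equation with powers of $\rho$ and using the Poincar\'e inequality gives $\|\rho\|_{p'}\le C$. Let $G=(1+\rho^2+|\nabla\rho|^2)^{1/2}$ and $p\ge4$. Integrate Bochner's formula for $|\nabla\rho|^2$ against $G^pd\nu$, moving the derivative off $\Delta\rho=F+\langle\nabla f,\nabla\rho\rangle$ and absorbing the Ricci term by \eqref{hardyeq}. This gives
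$$\int G^p|\nabla^2\rho|^2d\nu\lesssim\int G^{p+2}(1+F^2+|\nabla f|^2)d\nu.$$
On the other hand, $\int G^{p+1}|\nabla\rho|^2d\nu=-\int\rho\dv_f(G^{p+1}\nabla\rho)d\nu\lesssim\int|\rho|G^{p+1}(|F|+|\nabla^2\rho|+G)d\nu$. Hence
$$\int G^{p+3}d\nu\lesssim\int G^{p+2}(1+\rho^2+F^2+|\nabla f|^2)d\nu,$$
and H\"older's inequality completes the proof.
\end{proof}

\subsection{Plateaus}
A {\em plateau} is a sequence of flows, base points and intervals $I=[s_-,s_+]$ in one regime, such that $|I|\to\infty$, every sequence $s\in I$ is self-similar, and $\sup_I|\cW-\cW_*|\to0$ for some constant $\cW_*$. All the resulting models have entropy $\cW_*$. Statements about a plateau are meant to hold far enough along the sequence, with constants which may depend on the plateau but not on the index.

Let $e(s)^2=\int_s^{s+1}\|S\|_2^2$ if $[s,s+1]\subset I$, and $e(s)=1$ otherwise. Define
$$\delta(s)=\sup_{s'}\,(1+|s-s'|)^{-10}e(s').$$
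Then $\delta(s')\le(1+|s-s'|)^{10}\delta(s)$, and $\delta(s)\ge c(1+L)^{-10}$ if $s$ is at distance $L$ from an end of $I$. We write
$$b\preceq\delta^\alpha\quad\text{if }\ b\le C_\eps\delta^{\alpha-\eps}\text{ for every }\eps>0.$$

Solve the heat equation from time $s_-$ with initial value $d_{s_-}$. The solution is Lipschitz, and by (F1), applied at every base point, it stays within bounded distance of $d_{s_-}$. Composing it with a cutoff gives a function $\chi$ which, for all $s\in I$, equals $1$ on a large ball $B_{s_-}(r)$, is supported in $B_{s_-}(2r)$, and satisfies $|\nabla\chi|+|(\partial_s-\Delta)\chi|\le C$. By (F1), $\nu\{\chi\ne1\}\le C\exp(-ce^{s-s_-})$. So a term which is supported in $\{\chi\neq1\}$ and bounded by $e^{C(s-s_-)}(1+|\nabla f|)$ is $O(\delta^{10})$ in every $L^p(\nu)$. We call such terms {\em negligible}.

\begin{lemma}\label{small}
On a plateau, $\|w-\cW\|_1\preceq\delta^2$, and $\int_s^{s+1}\|(1+d_s+|\nabla f|)^pS\|_2^2\preceq\delta^2$ for every $p$. For $q=9/8$,
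\begin{equation}\label{wq}
\Big(\int_s^{s+1}\|w-\cW\|_q^q\Big)^{1/q}\le C\delta^{3/2}.
\end{equation}
\end{lemma}
\begin{proof}
The estimate for $S$ follows from H\"older's inequality, Lemma \ref{hardy} and (F4). Lemma \ref{hardy} also bounds $\int_s^{s+1}\|w\|_2^2$. Let $\phi$ solve the heat equation with $\phi=\operatorname{sign}(w-\cW)$ at time $s$, and let $\bar\phi=\int\phi\,d\nu$. At time $s+M$ we have $|\nabla\phi|\le Ce^{-M/2}$, so $\|\phi-\bar\phi\|_2\le Ce^{-M/2}$. Choose $M$ within distance one of $4\log(1/\delta)$ so that $\|w\|_2\le C$ at time $s+M$. By \eqref{perelman},
$$\|w-\cW\|_1=\int(\phi-\bar\phi)w\,d\nu\le Ce^{-M/2}+4\int_s^{s+M}\|S\|_2^2\le C(1+M)^{21}\delta^2.$$
Interpolation between $L^1$ and $L^2$ gives \eqref{wq}, since $2\cdot\frac79>\frac32$.
\end{proof}

\section{Entropy and weighted volume}\label{sec4}

Put $\mu=f-\cW-n$, so that $\int e^{-\mu}dV=e^{\cW+n}$. On sections of $-kK_X$ consider the operators
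$$\cK\sigma=\nabla_\xi\sigma+k(\mu-|\nabla f|^2)\sigma,\qquad L_\xi\sigma=\nabla_\xi\sigma-k(\Delta f)\sigma.$$
Both are derivations. For holomorphic $\sigma$, direct calculation gives
\begin{equation}\label{K}
L_\xi\sigma-\cK\sigma=k(\tr S-w+\cW)\sigma,\qquad |\bar\partial\cK\sigma|\le C|S|(|\nabla\sigma|+|\nabla f||\sigma|).
\end{equation}
Fix a cutoff $\zeta$ on $\mathbb R$ which equals $1$ up to a large value, and put $(\sigma,\sigma')=\int\zeta(f)\langle\sigma,\sigma'\rangle dV$. The field $J\nabla f$ preserves $f$ and $dV$. Therefore $(\cK\sigma,\sigma')=(\sigma,\cK\sigma')$ for holomorphic sections.

\subsection{The weighted volume}\label{volume}
Let $Z$ be a model. For suitable $k>0$, the ring $\bigoplus_l\cR^{lk}$ is generated by nonzero homogeneous elements $\sigma_0,\dots,\sigma_N\in\cR^k$ and $z_1,\dots,z_{N'}\in\cR^0$, the latter of positive weight. They define a proper embedding $\Phi=([\sigma],z)$ into $\mathbb A=\cp^N\times\mathbb C^{N'}$. Let $\eta^0$ be the vector of their weights and $\Pi=\{\max|z_a|\le e^3\}$. We need two properties of $\Phi$ on $\Pi$:
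\begin{enumerate}
\item[(G)] at each point at most $n+1$ of the inequalities $|\sigma_j|\ge e^{-3}\max_l|\sigma_l|$, $|z_a|\ge e^{-3}$ hold;
\item[(J)] $\Phi^*\omega_{\mathbb A}^n\le C(\max_j|\sigma_j|)^{-2/k}dV$, where $\omega_{\mathbb A}$ is the standard metric.
\end{enumerate}
Any $n+2$ generators satisfy a homogeneous polynomial relation. Multiply the generators by $e^{bc_\alpha}$, where the $c_\alpha$ are rationally independent and $b$ is large. Then one monomial of this relation dominates all the others wherever the corresponding $n+2$ inequalities hold on $\Pi$. So we may assume (G).

The Jacobian of $n+1$ generators $g_\alpha\in\cR^{k_\alpha}$ is
$$\mathfrak J=\sum_\alpha(-1)^\alpha k_\alpha g_\alpha\bigwedge_{\beta\ne\alpha}\nabla g_\beta.$$
If $l\ge1$ of them are among the $\sigma_j$, it is a holomorphic section of $-(lk-1)K$. So $\mathfrak J^k$ equals a polynomial in the generators, of degree $lk-1$ in $\sigma$, and these relations give (J).

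Note that (G) and (J) also hold for lifts of the generators to $X$, as soon as each of these finitely many relations $\Theta=0$, of degree $l$ in $\sigma$, holds in the approximate form
\begin{equation}\label{approx}
|\Theta|\le o(1)\max_j|\sigma_j|^l\quad\text{on }\Pi.
\end{equation}
On $X$, the set $\Pi$ is taken inside a fixed ball $B_s(r)$, near whose boundary $\max|z_a|>e^3$.

Let $M(y)$ be the convolution of $\max y_j$ with a smooth product kernel which is positive exactly on $(-\frac12,\frac12)^{N+1}$. Let $\kappa$ be smooth, zero on $(-\infty,-1]$, with $\kappa''>0$ afterwards and $\kappa''$ bounded. For $Q\ge1$ put
$$G=\frac1kM(\log|\sigma_0|^2,\dots,\log|\sigma_N|^2)+Q\sum_a\kappa(\log|z_a|^2),\qquad \omega_G=\ric+\ddbar G\ge0.$$
The gradient $m$ of $G$ in the logarithmic variables takes values in the polyhedron $\{m_\alpha\ge0,\ \sum_jm_j=1/k\}$. By (G), it maps $\{\max|z_a|<1\}$ into the faces of dimension at most $n$, and $\omega_G^n=0$ over the faces of smaller dimension. Over an open $n$-dimensional face $F$, the form $\omega_G$ is pulled back from a toric form by $n$ of the functions $\sigma_j/\sigma_l$, $z_a$. By (G) these define a proper map onto a connected Reinhardt domain, of some degree $d_F\ge0$. So $m$ pushes $\omega_G^n/(2\pi)^nn!$ forward from $\{\max|z_a|<1\}$ to $\sum d_F\,dm|_F$, restricted to $\{m_a<Q\kappa'(0)\}$. The integers $d_F$ are bounded, and they do not change under deformations which preserve (G). We may thus assume that they are the same for all lifts along our sequence. For $\eta$ with all $\eta_a>0$ define the smooth convex function
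$$\cV(\eta)=\sum_Fd_F\int_Fe^{-\langle\eta,m\rangle}dm.$$

In the next two lemmas $\sigma_j,z_a$ are lifts of the generators at time $s$, and $\eta$ is close to $\eta^0$.

\subsection{An approximate Duistermaat-Heckman formula}
\begin{lemma}\label{DH}
Let $K>r$. Suppose that the $z_a$ are defined on $B_s(K)$, where $|z_a|+|\nabla z_a|\le K^C$, and that $\max|z_a|>1$ on $B_s(K)\setminus B_s(r)$. Let $\eps$ bound $\|S\|_2$, the $L^2(\nu)$ norms of $\cK z_a-\eta_az_a$ on $B_s(K)$, and those of $\cK\sigma_j-\eta_j\sigma_j$ on $B_s(r)$. Then
$$|e^{\cW+n}-\cV(\eta)|\le C(QK)^C(\eps+e^{-cQ}+e^{-cK^2}).$$
\end{lemma}
\begin{proof}
Let $(\omega_t,\mu_t)$ be an affine path of closed $(1,1)$-forms and functions with
$$\dot\omega=\ddbar\phi+E_1,\qquad \iota_\xi\omega_t=i\bar\partial\mu_t+E_2,\qquad \dot\mu=\xi\phi+E_3.$$
Integrate by parts and use $n\,\partial\phi\wedge\iota_\xi\omega_t\wedge\omega_t^{n-1}=(\xi\phi)\omega_t^n$. Up to the terms from a cutoff function,
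$$\Big|\frac d{dt}\int e^{-\mu_t}\omega_t^n\Big|\lesssim\int e^{-\mu_t}(|E_1|+|E_2||\nabla\phi|+|E_3|)(1+|\omega_t|)^ndV.$$
First start at $(\omega,\mu)$ on $B_s(K)$, with $\phi=Q\sum\kappa(\log|z_a|^2)$, $E_1=0$ and $\dot\mu=\sum\eta_am_a\ge0$. The errors $E_2,E_3$ are at most $(QK)^C\sum|\cK z_a-\eta_az_a|$, and the cutoff costs $(QK)^Ce^{-cK^2}$. At the end of this path the integrand carries a factor $e^{-cQ}$ wherever $\max|z_a|\ge1$, so we can cut it off inside $B_s(r)$.

Then continue to $(\omega_G,\langle\eta,m\rangle)$, with $\phi=k^{-1}M-f$. Now $E_1$ is the form associated with $S^+$, the errors $E_2,E_3$ are controlled by $\cK\sigma_j-\eta_j\sigma_j$ and $\cK z_a-\eta_az_a$, and $\nabla\phi$ is bounded in $L^2$. The final integral, divided by $(2\pi)^nn!$, is $\cV(\eta)+O(Q^Ce^{-cQ})$.
\end{proof}

\subsection{An upper bound for the entropy}
Let $\Phi_t$, $\Pi_t$ and $G_t$ be defined as above after each generator is multiplied by $e^{t\eta_\alpha/2}$.

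\begin{lemma}\label{upper}
Let $\ell\ge2$ and let $[s,s+\ell]$ lie in one regime. Suppose that $z_a(x_0)=0$ and that $\Phi_t$ satisfies {\rm(G)} and {\rm(J)} on $\Pi_t$ for $0\le t\le\ell$. Then
$$\cW(s)+n\le\log\cV(\eta)+C\ell^{-1}\log\ell,$$
where $C$ does not depend on $\ell$.
\end{lemma}
\begin{proof}
Take $\Lambda=C_1\log\ell$ and $Q=C_2\Lambda$ with $C_1,C_2$ large. Let $u$ be a bounded Ricci potential on $B_s(r)$, so that $G_t-u$ is $\omega$-plurisubharmonic. Subtract a bounded constant from $u$ so that $G_0\ge u$. The function $G_t$ is convex in $t$, and $\partial_tG_t=\langle\eta,m\rangle\ge-C$. This derivative exceeds $\Lambda$ wherever some $e^{t\eta_a}|z_a|^2\ge1$, in particular near $\partial B_s(r)$.

{\em Step 1: envelopes.} We use standard pluripotential theory \cite{GZ}, in the manner of \cite{RWN}. For $\lambda\le\Lambda$ different from the numbers $\eta_j/k$, put
$$G^\lambda=\min_{0\le t\le\ell}(G_t-\lambda t).$$
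The minimum is attained at a single $t$. The function $G^\lambda$ is convex in the logarithmic variables, so $G^\lambda-u$ is $\omega$-plurisubharmonic. Consider a point where $0<t<\ell$. By (G), a local potential of $\ric+\ddbar G^\lambda$ is a convex function of the logarithmic moduli of at most $n$ holomorphic functions, and it is affine in the direction of $\eta$. Its Monge-Amp\`ere measure therefore vanishes there. Where $t=\ell$ this measure is at most that of $G_\ell$, and $\langle\eta,m\rangle\le\lambda$. Since $t>0$ on $\{G^\lambda<u\}$, the normalized mass of this set is at most
$$\mathsf v(\lambda)=\sum_Fd_F\big|F\cap\{\langle\eta,m\rangle\le\lambda\}\big|.$$
Extend $\min(0,G^\lambda-u)$ by zero to $X$, and let $\phi_\lambda$ be its $\omega$-plurisubharmonic envelope. The Monge-Amp\`ere measure of $\phi_\lambda$ is carried by the contact set, and it is bounded there by that of the function which $\phi_\lambda$ touches. Its total mass is the volume of $X$. Hence
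\begin{equation}\label{contact}
\int_{\{\phi_\lambda<0\}}dV\le\mathsf v(\lambda).
\end{equation}

The function $h=\min(\Lambda\ell,G_\ell-u)$ extends continuously to $X$ by the value $\Lambda\ell$, and $\phi_\lambda+\lambda\ell\le h$. Regularizing the envelope of $h$, we find a smooth K\"ahler potential $\phi$ with $-C\ell\le\phi\le h+1$ and $\phi\ge\phi_\lambda+\lambda\ell$ for all $\lambda$. Let $\gamma_t$, $0\le t\le\ell$, be Chen's geodesic \cite{Ch} from $0$ to $\phi$, and $v=\dot\gamma_0$. By the comparison principle, $v\ge-C$ and $\gamma_t\ge\phi_\lambda+\lambda t$. Thus $v\ge\lambda$ on $\{\phi_\lambda=0\}$, and \eqref{contact} gives
\begin{equation}\label{expv}
\int_{\{v<\Lambda\}}e^{-v}dV\le\cV(\eta).
\end{equation}

{\em Step 2: convexity.} Rescale the flow by a constant so that $\tau=1$ at time $s$. Write it as $\omega(t')$, $0\le t'\le b$, where $t'=b$ corresponds to $t_0$. Then $0\le1-b\le e^{-\ell}$. For a smooth $\eps$-geodesic $\gamma^\eps_t$ with the same ends as $\gamma_t$, solve
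$$\partial_{t'}\Psi=\log\frac{(\omega(t')+\ddbar\Psi)^n}{\omega(t')^n},\qquad \Psi|_{t'=0}=\gamma_t^\eps.$$
Differentiating twice in $t$, we find that along each of these flows
$$(\partial_{t'}-\Delta)(\Psi_{tt}-|\nabla\Psi_t|^2)=|\nabla^{2,0}\Psi_t|^2\ge0.$$
So $\Psi$ remains convex in $t$. At $t=0$ we have $\Psi=0$, and $\Psi_t$ solves the heat equation of the given flow. Let $\psi$ be the solution with initial value $\phi$. Letting $\eps\to0$ we obtain
\begin{equation}\label{convex}
\ell\int v\,d\nu\le\psi(x_0,b).
\end{equation}

{\em Step 3: the value at the base point.} The maximum principle gives $|\psi|\le C\Lambda\ell$. The scalar curvature bound gives $|\log(\omega(t')^n/\omega^n)|\le A|\log(1-t')|$. So by Jensen's inequality
$$e^{\psi(b)-\phi}\omega^n\le C\Big(\omega^n+\int_0^b(\omega(t')+\ddbar\psi)^ndt'\Big).$$
By \eqref{potential}, on $B_s(r)$ the form $\omega(t')$ differs from $(1-t')k^{-1}\Phi^*\omega_{FS}$ by $\ddbar$ of a bounded function. By the Chern-Levine-Nirenberg inequality, the right side therefore has mass at most $C(\Lambda\ell)^n$ on $\{\max|z_a|<1\}$. On the smaller set $\Pi'=\{\max e^{\ell\eta_a}|z_a|^2<e^{-1}\}$, property (J) gives $\Phi_\ell^*\omega_{\mathbb A}^n\le Ce^{-\phi}\omega^n$. Thus
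$$\int_{\Pi'}e^{\psi(b)}\Phi_\ell^*\omega_{\mathbb A}^n\le C(\Lambda\ell)^n.$$
The potentials of $\Phi^*\omega_{FS}$ and $\Phi_\ell^*\omega_{FS}$ differ by $O(\ell)$, and $1-b\le e^{-\ell}$. Hence $\psi(b)$ is $\Phi_\ell^*\omega_{FS}$-plurisubharmonic up to a bounded function. The map $\Phi_\ell$ from $\Pi'$ to the product of $\cp^N$ and a fixed polydisc is proper, and it sends $x_0$ into $\cp^N\times\{0\}$. It is finite because $-K$ is positive on $B_s(r)$. Lelong's sub-mean value inequality on analytic cycles now gives $\psi(x_0,b)\le C\log\ell$.

{\em Step 4.} Put $\tilde v=v$ on $\{f\le\Lambda/2\}$ and $\tilde v=\max(v,f)$ elsewhere. The first set has volume at most $e^{\Lambda/2}$. By (F1), \eqref{expv} and \eqref{convex},
$$\int e^{-\tilde v}dV\le\cV(\eta)+Ce^{-c\Lambda},\qquad \int\tilde v\,d\nu\le C\ell^{-1}\log\ell+Ce^{-c\Lambda}.$$
Jensen's inequality gives $\int f\,d\nu\le\int\tilde v\,d\nu+\log\int e^{-\tilde v}dV$, and we conclude by \eqref{nash}.
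\end{proof}

\subsection{The minimum of the weighted volume}
List the sections $\mathfrak J^k$, the monomials which occur in the relations of Section \ref{volume}, and those which occur in a set of generators of the ideal of $\Phi(Z)$. A vector $\eta$ assigns a weight to each of them, the weight of $\mathfrak J$ being the sum of the weights of its entries. Let $\mathfrak t$ be the space of those $\eta$ which give the same weight to any two members of the list that have the same degree and are not orthogonal on $Z$. This is a rational subspace containing $\eta^0$. For $\eta\in\mathfrak t$ each relation splits into $\eta$-homogeneous relations. So $\eta$ generates automorphisms of the ring, and $\Phi_t$ satisfies (G) and (J) on $Z$ uniformly in $t$.

\begin{lemma}\label{minimum}
For $\eta\in\mathfrak t$ near $\eta^0$ we have $\cV(\eta)\ge\cV(\eta^0)=e^{\cW(Z)+n}$. The set $\Gamma$ of all weights of all the spaces $\cR^k$, over all models, is countable.
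\end{lemma}
\begin{proof}
Choose the times of the approximating sequence so that $\|S\|_2\to0$. For fixed $K$ and $\eta=\eta^0$, the number $\eps$ of Lemma \ref{DH} tends to $0$, by smooth convergence on $Z_{reg}$ and Lemma \ref{hardy}. Letting $Q=K\to\infty$ gives the equality. For $\eta\in\mathfrak t$ and fixed $\ell$, Lemma \ref{upper} applies far along the sequence, after we subtract the constants $z_a(x_0)$. These tend to $\int_Zz_a\,d\nu=0$, because holomorphic functions solve the heat equation. Letting $\ell\to\infty$ gives the inequality.

If the Hessian of $\cV$ vanishes on $\eta\in\mathfrak t$, then $\eta$ vanishes on the $n+1$ generators belonging to a face with $d_F>0$. These are algebraically independent, so the automorphisms generated by $\eta$ are trivial and $\eta=0$. Thus $\cV$ is strictly convex on $\mathfrak t$, and $\eta^0$ is determined by the pair $(\cV,\mathfrak t)$. There are only countably many such pairs. Every weight on $Z$ is a rational combination of the entries of $\eta^0$.
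\end{proof}

\section{Decay of the entropy}\label{sec5}

Throughout this section we fix a plateau.

\subsection{Growth of holomorphic sections}
Put $\|\sigma\|_{(s)}^2=\int_{\{f<b\}}|\sigma|^2d\nu$ at time $s$. Here $b$ is any constant which is large compared with the radius $r$ under consideration. Let $s_0\in I$, and let $\lambda'<\lambda$ lie outside $\Gamma$, with no weight of $\cR^k$ in $[\lambda',\lambda]$ for the model at $s_0$. Let $H$ be the span of lifts at time $s_0$ of a basis of $\cR^k_{<\lambda}$, defined on balls whose radii tend to $\infty$.

\begin{lemma}\label{dichotomy}
Let $s_0\le s\le s'$ lie in $I$.
\begin{enumerate}[label=(\arabic*)]
\item At time $s$, the space $H$ converges to the space $\cR^k_{<\lambda}$ of the model at $s$. For $h\in H$ we have $\|h\|_{(s')}\ge ce^{-\lambda'(s'-s)/2}\|h\|_{(s)}$.
\item A holomorphic section $\sigma$ on the set $\{f<b\}$ at time $s$ can be written as $h+\sigma'$, with $h\in H$, $\|h\|_{(s)}\lesssim\|\sigma\|_{(s)}$ and
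$$\sup_{B_{s+t}(r)}|\sigma'|\le Ce^{-\lambda t/2}\|\sigma\|_{(s)}\qquad\text{for }0\le t\le s'-s.$$
\end{enumerate}
\end{lemma}
\begin{proof}
By (F1) we can fix $M$ so that the set $\{f<b\}$ at time $s+M$ lies well inside the one at time $s$. Call $\sigma$ {\em fast} at $s$ if $\|\sigma\|^2_{(s+M)}\le e^{-\lambda M}\|\sigma\|^2_{(s)}$, and {\em slow} otherwise. On a model, $\|\sigma\|^2_{(s)}=\sum a_\alpha e^{-\lambda_\alpha s}$ with $a_\alpha\ge0$ and $\lambda_\alpha\in\Gamma$.

A section which is fast at $s+M$ is fast at $s$. Otherwise, normalizing counterexamples at time $s+M$, we obtain a nonzero section on a model which satisfies the two opposite weak inequalities. By the Cauchy-Schwarz inequality it has weight $\lambda$, which is impossible. The same applies to $\lambda'$.

Let $N(s)$ be the largest dimension of a space whose nonzero elements are slow at $s$. Along a convergent sequence, $N(s)$ eventually equals $\dim\cR^k_{<\lambda}$: Lemma \ref{lifts} gives one inequality, and passing to the limit gives the other. Times at distance at most one have the same model. So $N$ is constant on $I$.

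The nonzero elements of $H$ are slow for $\lambda'$ at $s_0$, hence at all times in $s_0+M\mathbb N$. If $s-s_0\to\infty$, their normalized limits at $s$ are therefore defined on the whole model and have only weights below $\lambda'$. This is clear if $s-s_0$ is bounded. Comparing dimensions proves (1).

For (2) we may assume that the restriction of $\sigma$ to time $s'$ is not in $H$. Then $H\oplus\mathbb C\sigma$ has dimension $N+1$, so it contains a nonzero $\sigma'$ which is fast at the first time of $s+M\mathbb N$ after $s'$, and hence at all earlier ones. It is not in $H$, so we can write $\sigma'=\sigma-h$. At time $s$, the section $h$ is slow for $\lambda'$ and $\sigma'$ is fast for $\lambda$. This forces $\|h\|_{(s)}\lesssim\|\sigma\|_{(s)}$. The pointwise bound follows from the interior estimates.
\end{proof}

\begin{lemma}\label{separate}
There are $\lambda_0,r_0$ such that the following holds for $k=0$, $\lambda>\lambda_0$ and $r\ge r_0$. If $s\ge s_0$ and $d_s(x)=r$, then some $h\in H$ has $\|h\|_{(s)}\le1$ and $|h(x)-h(x_0)|\ge c$.
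\end{lemma}
\begin{proof}
Fix $b_0$ larger than all critical values of $f$ on all models. By Lemma \ref{dichotomy}(1), it suffices to find $\lambda_0$ such that on every model the functions with weights in $(0,\lambda_0]$ have no common zero on $\{f\ge b_0\}$. By homogeneity we need only consider $\{f=b_0\}$.

Suppose that $p_j\in Z_j$ is such a zero for $\lambda_0=j$. Choose approximations of the $Z_j$ so accurate that bounded holomorphic functions on $B_s(j)$ are within $1/j$ of holomorphic functions on a slightly smaller ball of $Z_j$. They form a self-similar sequence. Its limit has a function of positive weight which does not vanish at $\lim p_j$. Lifting it, we obtain uniformly bounded holomorphic functions on $\{f<b_0+2\}\subset Z_j$ whose values at $p_j$ differ from their constant terms by at least $c$. But the part of weight larger than $j$ of such a function is $O(e^{-cj})$ on $\{f\le b_0\}$, by homogeneity and the mean value inequality. This is a contradiction.
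\end{proof}

\subsection{Approximate eigenvectors}
\begin{lemma}\label{eigen}
Take $s_0=s_-$, and let $s\in I$ with $\delta=\delta(s)\to0$. After moving $s$ by at most one, $\|S\|_2\preceq\delta$, and $H$ has a basis $\sigma_\alpha$ converging to a homogeneous basis of $\cR^k_{<\lambda}$ such that, for real numbers $\eta_\alpha$ and every fixed $r$,
$$\|\cK\sigma_\alpha-\eta_\alpha\sigma_\alpha\|_{L^2(B_s(r))}\preceq\delta.$$
If $k=0$, then also $\|\chi(\cK\sigma_\alpha-\eta_\alpha\sigma_\alpha)\|_2\preceq\delta$.
\end{lemma}
\begin{proof}
By Lemma \ref{small} we can choose times $s=s^0>s^1>\cdots>s^{j_*}$, spaced about $M$ apart and ending near $s_-$, at which $\|(1+|\nabla f|)S\|_2\preceq\delta(s^j)$. Let $\sigma\in H$ with $\|\sigma\|_{(s)}=1$, and put $\kappa_j=(1+j)^{10}e^{\lambda'(s-s^j)/2}$. By \eqref{K}, Lemma \ref{lifts} and H\"ormander's estimate, on any ball of fixed radius at time $s^j$ there is a holomorphic $g_j$ with $\kappa_j^{-1}\|\cK\sigma-g_j\|_{L^2}\preceq\delta$.

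We claim that $\kappa_j^{-1}|g_j-g_{j+1}|\preceq\delta$ on such balls, uniformly in $j$. Normalize $\sigma$ at time $s^j$. We must bound the difference by $\delta(s^j)^{1-\eps}$, and we may consider a sequence with $\delta(s^j)\to0$. We have
\begin{equation}\label{xidot}
\partial_s\xi^i=\nabla_lf_{\bar i\bar l}-w_{\bar i}
\end{equation}
in unitary frames. So by \eqref{K} and Lemma \ref{small}, $g_j-g_{j+1}\preceq\delta(s^j)$ as a distribution on a small regular ball. As it is holomorphic, the same holds pointwise. It is also bounded on every fixed ball. Therefore the functions $\log|g_j-g_{j+1}|/|\log\delta(s^j)|$, taken on larger and larger balls, converge to $-\infty$ or to a nonpositive plurisubharmonic function on $Z_{reg}$ which is at most $-1$ on an open set. Such a function is constant, since $Z$ is quasi-projective. The mean value inequality turns this into a uniform bound on fixed balls, which proves the claim.

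Write $g_l=g_{j_*}+\sum_{j\ge l}(g_j-g_{j+1})$ and apply Lemma \ref{dichotomy}(2) to each term. Note that $\delta\ge c(1+j_*)^{-10}$. As $\lambda'<\lambda$, the remainders can be summed. We obtain $h_l\in H$ such that $\kappa_l^{-1}|g_l-h_l|\preceq\delta$ on $B_{s^l}(r)$. By Lemma \ref{dichotomy}(1), also $((1+l)\kappa_l)^{-1}\|h_l-h_0\|_{(s^l)}\preceq\delta$. Let $\mathcal T$ be the compression of $\cK$ to $H$ for the product $(\cdot,\cdot)$ at time $s$. Then $\|\mathcal T\sigma-h_0\|_{(s)}\preceq\delta$, and consequently
\begin{equation}\label{local}
e^{-\lambda(s-s^l)/2}\|\cK\sigma-\mathcal T\sigma\|_{L^2(B_{s^l}(r))}\preceq\delta\qquad\text{for all }l.
\end{equation}
The operator $\mathcal T$ is Hermitian. An orthonormal basis of eigenvectors proves the first assertion.

Let $k=0$ and $E=\chi(\xi\sigma-\mathcal T\sigma)$. From \eqref{xidot} and \eqref{perelman},
$$(\partial_s-\Delta)\xi\sigma=-f_{\bar i\bar l}\sigma_{il}-w_{\bar i}\sigma_i=\dv_fY,\qquad |Y|\le C|S||\nabla\sigma|.$$
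By (F1) and Lemma \ref{dichotomy}(1), $|\nabla\sigma|$ grows at most polynomially in the distance. So Lemma \ref{small} bounds $Y$ in $L^2$. By the energy estimate, $E(s^l)$ differs from the heat flow of $E(s^{l+1})$ by at most $C_\eps\delta^{1-\eps}\kappa_l$ in $L^2(\nu)$. Split $E(s^{l+1})$ into its parts inside and outside $B_{s^{l+1}}(r)$. By (F3), with $p=3/2$, the second part contributes at most $\nu\{d_{s^{l+1}}\ge r\}^{1/6}\|E(s^{l+1})\|_2$. For large $r$, \eqref{local} gives
$$\|E(s^l)\|_2\le e^{-\lambda M}\|E(s^{l+1})\|_2+C_\eps\delta^{1-\eps}e^{\lambda(s-s^l)/2}.$$
Iterating this inequality proves the last assertion.
\end{proof}

\subsection{A \L ojasiewicz type inequality}
\begin{prop}\label{loj}
Let $\eps>0$. If $s\in I$ is at distance $L\ge1$ from the nearer end of $I$, then
$$\cW_*-C_\eps\delta(s)^{1-\eps}\le\cW(s)\le\cW_*+C_\eps L^{-1+\eps}.$$
\end{prop}
\begin{proof}
Arguing by contradiction, it suffices to prove the inequalities along a subsequence of any sequence of times with $\delta\to0$ and $L\to\infty$. Let $Z$ be its model.

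{\em The lower bound.} Choose $k$ as in Section \ref{volume}. Apply Lemma \ref{eigen} to $0$ and to $k$, with $\lambda>\lambda_0$ so large that the nonconstant basis elements converge to generators. Rescale them so that (G) holds, and let $\eta\to\eta^0$ be the vector of eigenvalues.

Let $K=\delta^{-\eps}$. If $r_0<d_s(x)<K$, then $d_{s'}(x)=r_0$ for some $s'<s$ in $I$. Take $h$ from Lemma \ref{separate} at time $s'$. By Lemma \ref{dichotomy}(2) with a small positive exponent, $h$ differs from a constant by $O(e^{-c(s-s')})$ at time $s$. Hence $\max|z_a(x)-z_a(x_0)|\ge ce^{c(s-s')}$. So $\max|z_a|>1$ on $B_s(K)$ outside a fixed ball. Lemma \ref{DH} with $Q=\log^2\delta$ now gives
$$|e^{\cW+n}-\cV(\eta)|\preceq\delta.$$
By Lemma \ref{minimum}, it remains to prove that $\operatorname{dist}(\eta,\mathfrak t)\preceq\delta$.

Let $\Theta,\Theta'$ be members of the list defining $\mathfrak t$, evaluated on the lifts, and let $\eta(\Theta)$ denote the weight. We claim that $|(\cK\Theta-\eta(\Theta)\Theta,\Theta')|\preceq\delta$. For monomials this is the Leibniz rule. For $\Theta=\mathfrak J^k$, we may replace $\cK$ by $L_\xi$, using \eqref{K} and Lemma \ref{small}. In local coordinates one checks that $L_\xi$ differentiates $\mathfrak J$ entry by entry, even though $\xi$ is not holomorphic. So $L_\xi\mathfrak J-\eta(\mathfrak J)\mathfrak J$ is a sum of Jacobians in which one entry is $L_\xi g_\alpha-\eta_\alpha g_\alpha$. This entry is $\preceq\delta$ in $L^{9/8}$, if we choose the time $s$ so that \eqref{wq} holds there too. Move the derivative off it by Stokes' theorem. The other factors $\nabla g_\beta$ are $\partial$-closed, so the derivative falls on $f$ or on bounded holomorphic sections. Lemma \ref{hardy} then proves the claim. Since $\cK$ is symmetric,
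$$|\eta(\Theta)-\eta(\Theta')|\,|(\Theta,\Theta')|\preceq\delta.$$
Thus $\eta$ satisfies the linear equations of $\mathfrak t$ up to errors $\preceq\delta$, as required.

{\em The upper bound.} Fix generators on $Z$ satisfying (G), take $\eta=\eta^0$, and let $\eps'>0$ be small. Apply Lemma \ref{dichotomy}(2) to a lift of each generator, with an exponent slightly below its weight. The component in $H$ tends to $0$, so we obtain lifts $g_\alpha$ with
$$\sup_{B_{s+t}(r)}|g_\alpha|^2\le Ce^{-(\eta_\alpha-\eps')t},\qquad0\le t\le L.$$
Subtracting $z_a(x_0)$ preserves these bounds. Similar bounds follow for monomials and Jacobians. By Lemmas \ref{upper} and \ref{minimum}, it suffices to verify \eqref{approx} for $\Phi_t$ when $0\le t\le cL$. For a relation $\Theta$ of weight $\lambda_\Theta$ and degree $l$, this reads
\begin{equation}\label{want}
e^{t\lambda_\Theta}|\Theta|^2\le o(1)\max_j(e^{t\eta_j}|\sigma_j|^2)^l\quad\text{on }\Pi_t.
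\end{equation}

Choose monomials $\Theta_\beta$ which form a basis of $\cR^{lk}_{<d}$, where $d$ is large. Since $\Theta\to0$, Lemma \ref{dichotomy}(2) gives
$$\Theta=\sum c_\beta\Theta_\beta+\Theta',\qquad c_\beta\to0,\qquad \sup_{B_{s+t}(r)}|\Theta'|^2\le o(1)e^{-dt}\quad\text{for }t\le L.$$
The terms of weight at least $\lambda_\Theta$ satisfy \eqref{want}. The sum of the terms of smaller weight has squared norm $O(e^{-(\lambda_\Theta-C\eps')L})$ at time $s+L$, because everything else in the equation does. By Lemma \ref{dichotomy}(1), their coefficients are $O(e^{-c'L})$ when $\eps'$ is small. So these terms satisfy \eqref{want} for $t\le cL$.

Finally, apply Lemma \ref{separate} to a space $H$ spanned by monomials in the $z_a$. With Lemma \ref{dichotomy}(1), it shows that $\max|z_a|\ge ce^{-Ct'}$ on $B_s(r)\setminus B_{s+t'}(r)$. Hence $\Pi_t\subset B_{s+c_1t}(r)$ for large $t$, with $c_1>0$ independent of $d$. The norms on $-lkK$ at times $s$ and $s+c_1t$ differ by a factor at most $e^{Ct}$. So $\Theta'$ satisfies \eqref{want} if $d$ is large enough.
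\end{proof}

\begin{corr}\label{decay}
For $\eps>0$, the sum of $\delta(j)^2$ over the integers $j\in I$ at distance at least $L$ from the ends is at most $C_\eps L^{-1+\eps}$. Consequently $\sum_{j\in I}\delta(j)^p\le C_p$ for every $p>1$.
\end{corr}
\begin{proof}
Let $h(L)$ be the increase of $\cW$ on $[s_-+L,s_+-L]$, which is $2\int\|S\|_2^2$ over that interval. If $|I|\ge8L$, some $s\in[s_-+2L,s_-+3L]$ has $\delta(s)^2\lesssim(h(L)+L^{-1})/L$. By Proposition \ref{loj},
$$h(4L)\le C_\eps\Big(\frac{h(L)+L^{-1}}{L}\Big)^{(1-\eps)/2}+C_\eps L^{-1+\eps}.$$
Starting from $h\le C$, finitely many iterations give $h(L)\le C_\eps L^{-1+3\eps}$. This proves the first assertion. The second follows from H\"older's inequality on dyadic ranges of $L$.
\end{proof}

\section{The linearized flow}\label{sec6}

\subsection{One-forms modulo exact forms}
Let $v$ be a real function with $\cL v=0$, so that $\tau v$ solves the heat equation. Write $d^cv=Jdv$ and put
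$$D_v(s)=\min_\rho\|d^cv-d\rho\|_2.$$
If $\cL\rho=0$, then $\beta=d^cv-d\rho$ satisfies
\begin{equation}\label{bochner}
(\partial_s-\Delta)|\beta|^2=|\beta|^2-2|\nabla\beta|^2.
\end{equation}
Hence, for $0<t\le1$,
\begin{equation}\label{trivial}
D_v(s+t)\le e^{t/2}D_v(s),\qquad D_v(s+t)\le Ct^{-1/2}\|v(s)\|_2.
\end{equation}
Let $\Sigma\beta$ and $\mathrm A\beta$ be the symmetric and antisymmetric parts of $\nabla\beta$. If $\dv_f\beta=0$, integration by parts gives
\begin{equation}\label{korn}
\|\mathrm A\beta\|_2^2=\|\Sigma\beta\|_2^2+\tfrac12\|\beta\|_2^2+\int S(\beta,\beta)d\nu.
\end{equation}
From now on $\beta$ denotes the minimizer at time $s$, which satisfies $\dv_f\beta=0$, and $a=\|\Sigma\beta\|_2$. The derivative of $D_v^2$ can be computed by evolving the minimizing $\rho$ by $\cL\rho=0$. So \eqref{bochner} and \eqref{korn} give
\begin{equation}\label{evolution}
\frac d{ds}D_v^2=-4a^2-2\int S(\beta,\beta)d\nu.
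\end{equation}
Write $-J\beta=d\phi+\beta'$ with $\dv_f\beta'=0$ and $\int\phi\,d\nu=0$, and let $h_v$ be the $J$-invariant part of $\nabla^2v$.

\begin{lemma}\label{minimizer}
There is $M$ such that, if $D_v(s-M)\le1$, then at time $s$ the $L^{40}(\nu)$ norms of $\beta$, $\beta'$, $\phi$, $\nabla\phi$ and $\Delta_f\phi$, and the $L^2(\nu)$ norm of $\phi^2\nabla^2\phi$, are bounded. Moreover
\begin{equation}\label{killing}
\|\beta'\|_2+\|\nabla^2\phi-h_v\|_2\le C(a+\|S\|_2^{1/2}).
\end{equation}
\end{lemma}
\begin{proof}
Let $\beta_1$ be the evolution of the minimizer from time $s-M$. By \eqref{bochner} and (F3), it is bounded in $L^p(\nu)$ for any given $p$, if $M$ is large. In the time $t$, both $\gamma=\tau\beta_1$ and $\gamma=\tau J\beta_1$ solve the Hodge heat equation. Therefore
$$\Box\dv\gamma=2\langle\ric,\nabla\gamma\rangle,\qquad \Box|\gamma|^2=-2|\nabla\gamma|^2,\qquad \Box R=2|\ric|^2.$$
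After a constant rescaling of the flow, $\pm2\dv\gamma+|\gamma|^2-R$ are thus subsolutions. By \eqref{bochner} they are bounded in $L^2(\nu)$ at some intermediate time. So (F3) bounds $\dv\beta_1$ and $\dv J\beta_1$ in $L^p(\nu)$.

Now $\beta=\beta_1-d\rho$ with $\Delta_f\rho=\dv_f\beta_1$, and $\Delta_f\phi=-\dv J\beta_1+\langle J\beta,df\rangle$. Lemmas \ref{hardy} and \ref{elliptic} give the stated bounds.

The tensor $\mathrm A\beta=\mathrm A(d^cv)$ is $J$-invariant, so $\nabla(-J\beta)=h_v+O(|\Sigma\beta|)$. Its antisymmetric part is $\mathrm A\beta'$, whence $\|\mathrm A\beta'\|_2\lesssim a$. Applying \eqref{korn} to $\beta'$ gives $\|\beta'\|_2^2+\|\nabla\beta'\|_2^2\lesssim a^2+\|S\|_2$, and \eqref{killing} follows.
\end{proof}

If $h$ is the symmetric tensor of a closed $(1,1)$-form, then $\dv h=\frac12d\tr h$. Together with \eqref{perelman}, this gives for every function $\psi$
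\begin{equation}\label{parts}
\int\langle h,\nabla^2\psi\rangle d\nu=\int\big(\tfrac12\tr h\,\Delta_f\psi+h(\nabla f,\nabla\psi)\big)d\nu,\qquad \int\langle S,\nabla^2\psi\rangle d\nu=\tfrac12\int(w-\cW)\Delta_f\psi\,d\nu.
\end{equation}
Recall that $q=9/8$.

\begin{lemma}\label{drift}
We have
$$\frac d{ds}D_v^2\le C\big(\|S^+\|_q+\|w-\cW\|_q+\|S\|_2^{5/4}+\|S\|_2^{4/3}\big)D_v(s-M)^2.$$
\end{lemma}
\begin{proof}
Assume $D_v(s-M)=1$ and put $b=a+\|S\|_2^{1/2}$. The integral of $S^+(\beta,\beta)$ is $O(\|S^+\|_q)$. Next, $S^-(\beta,\beta)=-S^-(J\beta,J\beta)$. Replacing $J\beta$ by $-d\phi$ here costs $O(\|S\|_2b^{1/2})$, by \eqref{killing} and interpolation. We have
$$S^-(\nabla\phi,\nabla\phi)=\tfrac12\langle S-S^+,\nabla^2(\phi^2)\rangle-\phi\langle S^-,(\nabla^2\phi)^-\rangle.$$
By \eqref{parts}, the first term integrates to $O(\|w-\cW\|_q+\|S^+\|_q)$. The second integrates to at most
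$$\|S\|_2\,\|(\nabla^2\phi)^-\|_2^{1/2}\|\phi^2\nabla^2\phi\|_2^{1/2}\lesssim\|S\|_2b^{1/2}.$$
Now use Young's inequality and the term $-4a^2$ in \eqref{evolution}.
\end{proof}

\subsection{The $J$-invariant part of the defect}
The tensor $S^+$ nearly solves the linearized equation, and we exploit the dissipation in \eqref{evolution}.

\begin{lemma}\label{summable}
On a plateau, $\int_I\|S^+\|_q\,ds\le C$.
\end{lemma}
\begin{proof}
We may discard a bounded interval at each end, so that $\delta$ is small. Let $u$ be a Ricci potential given by Lemma \ref{lifts} at time $s_-$. Let $c(s)$ be a bounded solution of $c'-c=-\cW$, and put $b=\chi(f-u-c)$. Then
$$\cL b=-\chi(w-\cW)+\text{negligible terms},\qquad (\nabla^2b)^+=S^+\ \text{ where }\chi=1.$$
For an integer $j$, let $v_j$ solve $\cL v_j=0$ with $v_j=b$ at time $j-2M$. By \eqref{wq}, $\|b-v_j\|_q\lesssim\delta^{3/2}$ on $[j-2M,j+1]$, where $\delta=\delta(j)$. Put
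$$B_j=D_{v_j}(j),\qquad E_j=B_{j-M}+\delta,\qquad a_j^2=\int_j^{j+1}a^2,$$
where $a$ refers to $v=v_j$. We take the integer $M$ large. By (F3) and \eqref{trivial},
$$D_{v_j}(j-M)\lesssim E_j,\qquad |B_{j+1}-D_{v_j}(j+1)|\lesssim\delta^{3/2}.$$
Hence Lemma \ref{minimizer} applies to $v_j/CE_j$ on $[j,j+1]$, and \eqref{evolution} gives
\begin{equation}\label{B1}
B_{j+1}^2\le B_j^2-4a_j^2+C\delta^{1/2}E_j^2.
\end{equation}

In the rest of the proof, norms are taken over $X\times[j,j+1]$. Let $h=S^+-h_v$. It is the tensor of a closed $(1,1)$-form, and $\|h\|_2\lesssim E_j$ by \eqref{bochner}. Fix a small $c_0>0$. On the set where $f\le c_0|\log\delta|$ and the curvature radius is at least $\delta^{c_0}$, we have $h=(\nabla^2(b-v_j))^+$. There the interior parabolic $L^q$ estimate bounds $h$ by $C\delta^{3/2-Cc_0}$. By (F1) and (F4) the complement has measure at most $\delta^{c}$, and on it we use H\"older's inequality. Thus, for some $0<c<\frac12$,
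\begin{equation}\label{rough}
\|h\|_q\lesssim\delta^cE_j.
\end{equation}

Pair the identity $h_v=S-S^--h$ with $\nabla^2\phi$. Use \eqref{parts} for $S$ and $h$, and \eqref{killing} for $h_v$ and $S^-$. We find
$$\|h_v\|_2^2\lesssim(\|h_v\|_2+\delta)(a_j+\delta^{1/2}E_j)+(\delta^{3/2}+\|h\|_q)E_j.$$
By \eqref{korn} and \eqref{evolution}, $B_j^2\lesssim\|h_v\|_2^2+a_j^2+\delta E_j^2$. Therefore
\begin{equation}\label{B2}
B_j^2+\|h_v\|_2^2\lesssim a_j^2+\delta a_j+\delta^cE_j^2.
\end{equation}
Combining \eqref{B1} and \eqref{B2}, we get $B_{j+1}^2\le(1-c')B_j^2+C\delta^cB_{j-M}^2+C\delta^2$. The first few $B_j$ are bounded and $\delta$ varies subexponentially. So $B_j\lesssim\delta(j)$ by induction, and then $a_j\lesssim\delta(j)$ by \eqref{B1}. Now \eqref{rough} and \eqref{B2} give
$$\|S^+\|_q\lesssim(\delta a_j)^{1/2}+\delta^{1+c/2}.$$

The last term is summable by Corollary \ref{decay}. Consider a block of consecutive integers at distance between $L$ and $2L$ from the nearer end of $I$. By Corollary \ref{decay}, one of the $L/2$ integers preceding it has $\delta^2\lesssim L^{-2+\eps}$. Summing \eqref{B1} from there,
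$$\sum a_j^2\lesssim L^{-2+\eps}+\sum\delta^{5/2}\lesssim L^{-5/4+2\eps}.$$
By H\"older's inequality,
$$\sum(\delta a_j)^{1/2}\lesssim L^{1/2}\Big(\sum\delta^2\Big)^{1/4}\Big(\sum a_j^2\Big)^{1/4}\lesssim L^{-1/16+\eps}.$$
This is summable over dyadic $L$.
\end{proof}

\subsection{Proof of Theorem \ref{linear}}
\begin{prop}\label{bounded}
There is $C=C(X,\varpi,\theta,A)$ with the following property. For every $A$-controlled flow, base point, late time $s$ and solution of $\cL v=0$, the value of $D_v$ at all subsequent times is at most $CD_v(s)$. Moreover
$$|\ddbar(\tau v)|_{\omega(t_0)}(x_0)\le CD_v(s).$$
\end{prop}

Here the heat solution $\tau v$ is continued across the common end of the two regimes. At that time $\tau$ changes by a factor $2$, so $D_v$ changes by a bounded factor.

\begin{proof}
We claim that there is $\eps_0>0$ such that $D_v$ grows at most by the factor $\eps_0^{-1}$ on any interval, in one regime, on which $\cW$ increases by at most $\eps_0$. Otherwise there are intervals on which the increase of $\cW$ tends to $0$ and the growth factor tends to $\infty$. By \eqref{trivial} their lengths tend to $\infty$. We can remove pieces of slowly diverging length at both ends while keeping the growth unbounded. A subsequence is then a plateau. By Lemma \ref{summable}, \eqref{wq} and Corollary \ref{decay}, the coefficient in Lemma \ref{drift} has bounded integral over it. Gronwall's inequality gives a contradiction.

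Since $\cW$ is monotone and bounded, each regime is a union of boundedly many such intervals. This proves the first assertion. By \eqref{bochner}, $\int_{s'}^{s'+1}\|\ddbar v\|_2^2\lesssim D_v(s')^2$. Let $s'\to\infty$ in the second regime. The flow is smooth at $(x_0,t_0)$, so the left side tends to $|\ddbar(\tau v)|^2_{\omega(t_0)}(x_0)$.
\end{proof}

For late $t_1$, Theorem \ref{linear} follows from Proposition \ref{bounded} and \eqref{trivial}, since $\tau$ is comparable to $t_0-t$ in both regimes. On the remaining compact time interval the standard parabolic estimates and the maximum principle apply. \qed

\section{Proof of Theorem \ref{main}}\label{sec7}

We return to the unnormalized metrics and write $\tau=T-t$. Given a volume form $\Omega$, the flows we consider have the form
\begin{equation}\label{MA}
\tilde\omega=\tau\ric(\Omega)+\tilde\theta+\ddbar\tilde\varphi,\qquad \partial_t\tilde\varphi=\log\frac{\tilde\omega^n}{\Omega},
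\end{equation}
where $\tilde\theta$ is the pull-back of a K\"ahler form on $Y$. They exist until time $T$, because their classes remain K\"ahler.

\subsection{Stability}
Fix a solution $\omega$ of \eqref{KRF} as a reference. Say that two flows $\omega_1,\omega_2$ are {\em $\eps$-close} at time $t$ if $e^{-\eps}\omega_1\le\omega_2\le e^\eps\omega_1$ and if, on every $\omega(t)$-ball of radius $\sqrt\tau$, we can write $\omega_2-\omega_1=\ddbar\psi$ with $|\psi|\le\eps\tau$. In the next two lemmas $a$ is sufficiently close to $T$, and the constants depend only on the reference flow.

\begin{lemma}\label{scalar}
There is $A$ such that a flow $\tilde\omega$ which is $1$-close to $\omega$ on $[a,t_0]$ is $A$-controlled on $[\frac12(a+T),t_0]$.
\end{lemma}
\begin{proof}
Only the upper bound for $\tilde R$ needs proof, since $\tilde R\ge-C/\tau$ by the maximum principle. Work on a backward parabolic ball of the reference flow of size $c\sqrt\tau$. Let $P$ be given there by Corollary \ref{typeIpot}, put $\kappa=\log(\tilde\omega^n/\omega^n)$, and extend $\psi$ in time by $\partial_t\psi=\kappa$. Then $\tilde P=P+\psi+\tau\kappa$ solves \eqref{potential} for $\tilde\omega$, and $|\tilde P|\le C\tau$. As in \cite{JST,JS1}, Bochner's formula gives
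$$\tilde\Box\big(\tau^2\tilde R+|\nabla\tilde P|^2\big)=-n-|\nabla^{2,0}\tilde P|^2\le0.$$
The space-time average of this subsolution over a smaller ball is $O(\tau)$, by the evolution of the volume form and the energy estimate for $\tilde\Box\tilde P=-n$. Moser's iteration uses only the Sobolev inequality, the lower bound for $\tilde R$ and the cutoff functions of the reference flow. It gives $\tau^2\tilde R\le C\tau$.
\end{proof}

Consider a smooth family $\omega_x$, $x\in[0,1]$, of flows \eqref{MA} on $[a,T)$, with potentials $\varphi_x$ and forms $\theta_0+x\theta_1$. Let $\|\theta_1\|$ bound the $C^2$ norms of local potentials of $\theta_1$ on a fixed cover of $Y$, and put
$$\kappa=\frac{\sup|\partial_x\varphi_x(a)|+\|\theta_1\|}{T-a}.$$

\begin{lemma}\label{stability}
There are $M$ and $C$ with the following property. Suppose that $\omega_0$ is $\frac12$-close to $\omega$ on $[a,T)$, that $C\kappa\le\eps\le\frac14$, and that all $\omega_x$ are $\eps$-close to $\omega_0$ as long as $\tau\ge(T-a)/M$. Then they are $\eps$-close to $\omega_0$ on $[a,T)$.
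\end{lemma}
\begin{proof}
Suppose that all $\omega_x$ are $1$-close to $\omega$ up to a time $t_0$ with $T-t_0\le(T-a)/M$. We show that they are then $C\kappa$-close to $\omega_0$ at time $t_0$, even on balls of twice the radius. The lemma follows by continuity.

By Lemma \ref{scalar}, Proposition \ref{bounded} applies to each $\omega_x$ from a time $a'$ with $T-a'=c(T-a)$. Given $x_0$, choose a function $\rho$ on $Y$ of size $C\|\theta_1\|$ in $C^2$, with $\ddbar\rho=\theta_1$ on a neighborhood of definite size of $\varpi(x_0)$. Put $v=\partial_x\varphi_x+\rho$. Over that neighborhood $\ddbar v=\partial_x\omega_x$. The function $\Box v=\tr_{\omega_x}(\theta_1-\ddbar\rho)$ vanishes there, and it is $O(\|\theta_1\|)$ everywhere. By (F1) its $L^2(\nu)$ norm at the normalized time $s$ is at most $C\|\theta_1\|\exp(-ce^s)$. Duhamel's formula, \eqref{trivial} and Proposition \ref{bounded} therefore give
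$$|\partial_x\omega_x|_{\omega_x}\le C\kappa\quad\text{when }\tau\le\tfrac12(T-a'),$$
together with $D_{v/\tau}\le C\kappa$ at the end of the first regime.

The last bound says that $\bar\partial(v+i\rho')$ is small in $L^2(\nu)$ for some real function $\rho'$. Apply H\"ormander's estimate on the domain of Corollary \ref{typeIpot}. We get a holomorphic $h$ such that the mean square of $v-\operatorname{Re}h$ there is at most $(C\kappa\tau)^2$. Since $\partial_tv=\Delta v=O(\kappa)$ on this domain, Moser's iteration gives $|v-\operatorname{Re}h|\le C\kappa\tau$ on a large ball, first at that time and then at time $t_0$. Integrating the two estimates in $x$ completes the proof.
\end{proof}

\subsection{Flows on the same manifold}
\begin{prop}\label{global}
Two flows \eqref{MA} on $X\times[a,T)$ are uniformly equivalent.
\end{prop}
\begin{proof}
Join their initial metrics by a segment and let $\omega_x$ be the resulting flows. Fix $x_1\in[0,1]$ and take $\omega_{x_1}$ as the reference. On a compact time interval the flows depend smoothly on $x$. So Lemma \ref{stability} applies to a short segment with end point $x_1$, and all $\omega_x$ with $x$ near $x_1$ are uniformly equivalent to $\omega_{x_1}$. Finitely many such neighborhoods cover $[0,1]$.
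\end{proof}

\subsection{Localization}
In the situation of Theorem \ref{main}, the map $F$ induces an isomorphism of the germs $(Y,y)$ and $(Y',y')$, and we use it to identify the two neighborhoods. Choose a local potential $\varrho\ge0$ of $\theta$ which has a strict minimum $0$ at $y$, and let $U_r=\{\varrho<r\}$. Fix a small $r>0$, and choose the volume forms on $X$ and $X'$ to agree on $U_{4r}$. We absorb local potentials of the forms $\tilde\theta$ into $\tilde\varphi$. Then $\omega$ and $\omega'$ are given on $U_{4r}$ by bounded solutions $\varphi,\varphi'$ of one and the same equation \eqref{MA}. Since $\omega'$ dominates a fixed form from the base, $|\nabla\varrho|$ and $|\ddbar\varrho|$ are bounded for $\omega'$. Put $\tau_j=2^{-j}$ and $t_j=T-\tau_j$, and let $j_0$ be large.

\smallskip
{\em Step 1: a flow on $X$ which nearly agrees with $\omega'$.} Choose $b$ with $br>\sup|\varphi-\varphi'|+1$. A regularized maximum of $\varphi'$ and $\varphi+b(\varrho-2r)$ at time $t_{j_0}$ equals the first function on $U_r$ and the second outside $U_{3r}$. It defines a K\"ahler metric on $X$ in the class $[\omega(t_{j_0})+b\theta]$. Let $\tilde\omega$ be the flow starting there, with local potential $\tilde\varphi$. By Proposition \ref{global}, $\tilde\omega$ is uniformly equivalent to $\omega$. It remains to compare it with $\omega'$ near the fibre.

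The comparison principle on $X$ gives $\varphi+b(\varrho-2r)\le\tilde\varphi\le C$, with $C$ independent of $j_0$. The comparison principle on $U_{4r}$ then gives $\tilde\varphi\ge\varphi'$. By concavity, $\tilde\varphi-\varphi'$ is a subsolution of the heat equation of $\omega'$, and it vanishes initially on $U_r$. We compare it with a multiple of the barrier
\begin{equation}\label{barrier}
\exp\Big(\frac{\varrho-r'}{\sqrt{\tau_j}}+C\frac{t-t_j}{\tau_j}\Big),
\end{equation}
with $j=j_0$ and $r'=r$. We obtain $|\tilde\varphi-\varphi'|\le\eps_{j_0}$ on $U_{r/2}\times[t_{j_0},T)$, where $\eps_j=\exp(-\tau_j^{-1/5})$.

\smallskip
{\em Step 2: small surgeries on $X'$.} Take $\omega'$ as the reference flow. Put $r_{j_0}=r/2$ and $r_{j+1}=r_j-3\tau_j^{1/4}$, so that $r_j>r/4$. We construct flows $\omega^j$ on $X'\times[t_j,T)$ in the class of $\omega'$, with potentials $\varphi^j$, such that
\begin{enumerate}[label=(\alph*)]
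\item $\omega^j$ is $\sum_{j_0\le l<j}\eps_l^{1/2}$-close to $\omega'$ on $[t_j,T)$;
\item $|\tilde\varphi-\varphi^j|\le\eps_j$ on $U_{r_j}\times[t_j,T)$.
\end{enumerate}
We start with $\omega^{j_0}=\omega'$. Suppose that $\omega^j$ has been constructed.

By \cite[Lemma 3.1, Proposition 3.1]{JS2}, $\omega'(t)$ is equivalent to a fixed metric up to a power of $\tau$. By (a) the same holds for $\omega^j$. The interior estimates of \cite{SW} and Shi's estimates then bound each derivative of $\varphi^j$ by a power of $\tau^{-1}$ for $t\ge t_j+\tau_j/4$, uniformly in $j$. At a scale $\tau^N$, the equation for the difference between $\varphi^j$ and another solution is thus uniformly parabolic near zero, with bounded coefficients. The small perturbation theorem \cite{Wa} states that a sufficiently $C^0$-small solution of such an equation satisfies interior $C^{2,\alpha}$ estimates. Schauder theory then bounds its derivatives linearly by its $C^0$ norm. Since $\eps_j$ is smaller than every power of $\tau_j$, we get
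\begin{equation}\label{C4}
\|\tilde\varphi-\varphi^j\|_{C^4}\le\eps_j^{3/4}\qquad\text{on }U_{r_j-\tau_j^{1/4}}\times[t_{j+1},t_{j+2}].
\end{equation}

Let $\chi_j$ be a function of $\varrho$, supported in this set and equal to $1$ on $U_{r'}$, where $r'=r_j-2\tau_j^{1/4}$. For $x\in[0,1]$, start a flow on $X'$ at time $t_{j+1}$ with the potential
$$\varphi^j+x\chi_j(\tilde\varphi-\varphi^j).$$
By the maximum principle its potential stays within $\eps_j$ of $\varphi^j$. It is $\eps_j^{1/2}$-close to $\omega^j$ as long as $\tau\ge\tau_{j+1}/M$. Indeed, for a time $\tau_j^{2N}$ this follows from \eqref{C4} and the contraction mapping principle, and afterwards from the small perturbation theorem. Lemma \ref{stability} applies with $\kappa\le\eps_j/\tau_{j+1}$, and shows that the flow remains $\eps_j^{1/2}$-close to $\omega^j$ until time $T$. Let $\omega^{j+1}$ be the flow with $x=1$. It satisfies (a).

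The difference $\tilde\varphi-\varphi^{j+1}$ vanishes on $U_{r'}$ at time $t_{j+1}$, and it is at most $2\eps_j$ in absolute value there at all later times. Let $\mathcal B$ be $2\eps_j$ times the function \eqref{barrier}. On $U_{r'}$ we have $|\ddbar\mathcal B|_{\omega^{j+1}}\le C'\mathcal B/\tau_j\ll1$. So $\varphi^{j+1}+\mathcal B$ and $\varphi^{j+1}-\mathcal B$ are a supersolution and a subsolution of \eqref{MA}, if the constant in \eqref{barrier} is large. Hence
$$|\tilde\varphi-\varphi^{j+1}|\le C\eps_j\exp(-\tau_j^{-1/4})\le\eps_{j+1}\qquad\text{on }U_{r_{j+1}}\times[t_{j+1},T).$$
This is (b), and the induction is complete.

By \eqref{C4} and (a), $\tilde\omega$ is uniformly equivalent to $\omega'$ on $U_{r/4}\times[t_{j_0+1},T)$. Together with Step 1, this proves Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{maincor}}
Suppose that the curvature radius of one flow at $(x,t)$ is $r$. On the corresponding parabolic ball the other flow is uniformly equivalent to a fixed metric of bounded geometry at scale $r$. By \cite{SW} its curvature radius is at least $cr$. Short geodesics between points near the fibre stay in $U$, because $\omega(t)\ge c\theta$. So the distances, and their limits as $t\to T$, are comparable. This proves (1).

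For (2), apply Theorem \ref{main} to the product of $(X_y,\omega_y(t))$ with a flat torus.

For (3), compare $\omega(t)$ with a solution from Theorem \ref{GStheorem} along $E$, and with the same solution at a regular point along the other fibres. By (1) the flow is of Type I. Its blow-up limits along $E$ are therefore complete shrinking solitons of bounded curvature \cite{EMT}. The map $F$ is uniformly bi-Lipschitz for the rescaled metrics, so it converges to a biholomorphism between such a limit and the blow-up of $\mathbb C^n$. By \cite{CDS}, the only complete shrinking gradient K\"ahler-Ricci soliton with bounded Ricci curvature on this manifold is the FIK soliton. \qed

\begin{thebibliography}{99}
\bibitem{B1} Bamler, R. {\em Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018).
\bibitem{B2} Bamler, R. {\em Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.
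\bibitem{B3} Bamler, R. {\em Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem{BZ} Bamler, R. and Zhang, Q. S. {\em Heat kernel and curvature bounds in Ricci flows with bounded scalar curvature}, Adv. Math. 319 (2017); Part II, Calc. Var. Partial Differential Equations 58 (2019).
\bibitem{Be} Berman, R. {\em Relative K\"ahler-Ricci flows and their quantization}, Anal. PDE 6 (2013).
\bibitem{CHL} Chen, L., Hallgren, M. and Lavoyer, L. {\em K\"ahler-Ricci tangent flows in the analytic minimal model program}, arXiv:2608.19152.
\bibitem{Ch} Chen, X. {\em The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).
\bibitem{CS} Chiu, S.-K. and Sz\'ekelyhidi, G. {\em Higher regularity for singular K\"ahler metrics}, Duke Math. J. 172 (2023).
\bibitem{CCHZ} Cifarelli, C., Conlon, R., Hallgren, M. and Zhang, J. {\em Finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, arXiv:2609.16733.
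\bibitem{CM} Colding, T. and Minicozzi, W. {\em On uniqueness of tangent cones for Einstein manifolds}, Invent. Math. 196 (2014).
\bibitem{CDS} Conlon, R., Deruelle, A. and Sun, S. {\em Classification results for expanding and shrinking gradient K\"ahler-Ricci solitons}, Geom. Topol. 28 (2024).
\bibitem{CHM} Conlon, R., Hallgren, M. and Ma, Z. {\em Non-collapsed finite time singularities of the Ricci flow on compact K\"ahler surfaces are of Type I}, preprint, 2025.
\bibitem{DSz} Dervan, R. and Sz\'ekelyhidi, G. {\em The K\"ahler-Ricci flow and optimal degenerations}, J. Differential Geom. 116 (2020).
\bibitem{DS} Donaldson, S. and Sun, S. {\em Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014); Part II, J. Differential Geom. 107 (2017).
\bibitem{EMT} Enders, J., M\"uller, R. and Topping, P. {\em On Type-I singularities in Ricci flow}, Comm. Anal. Geom. 19 (2011).
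\bibitem{FIK} Feldman, M., Ilmanen, T. and Knopf, D. {\em Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons}, J. Differential Geom. 65 (2003).
\bibitem{GZ} Guedj, V. and Zeriahi, A. {\em Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.
\bibitem{GS} Guo, B. and Song, J. {\em On Feldman-Ilmanen-Knopf conjecture for the blow-up behavior of the K\"ahler Ricci flow}, Math. Res. Lett. 23 (2016).
\bibitem{HX} Hacon, C. and Xie, L. {\em On the K\"ahler MMP and the transcendental base-point-free theorem}, arXiv:2607.24986.
\bibitem{Ha} Hallgren, M. {\em The entropy of Ricci flows with Type-I scalar curvature bounds}, Adv. Math. 418 (2023).
\bibitem{HZ} Hallgren, M. and Zhang, J. {\em Singular K\"ahler-Ricci shrinkers and polarized Fano fibrations}, arXiv:2605.25213.
\bibitem{H} Hamilton, R. {\em Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
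\bibitem{HN} Hein, H.-J. and Naber, A. {\em New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).
\bibitem{HS} Hein, H.-J. and Sun, S. {\em Calabi-Yau manifolds with isolated conical singularities}, Publ. Math. IH\'ES 126 (2017).
\bibitem{JS1} Jian, W. and Song, J. {\em Type I estimates for the K\"ahler-Ricci flow I}, arXiv:2609.39620.
\bibitem{JS2} Jian, W. and Song, J. {\em Type I estimates for the K\"ahler-Ricci flow II}, arXiv:2610.22941.
\bibitem{JST} Jian, W., Song, J. and Tian, G. {\em Finite time singularities of the K\"ahler-Ricci flow}, arXiv:2310.07945.
\bibitem{LTZ} Li, Y., Tian, G. and Zhu, X. {\em Singular limits of K\"ahler-Ricci flow on Fano $G$-manifolds}, Amer. J. Math. 146 (2024).
\bibitem{P} Perelman, G. {\em The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
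\bibitem{RWN} Ross, J. and Witt Nystr\"om, D. {\em Analytic test configurations and geodesic rays}, J. Symplectic Geom. 12 (2014).
\bibitem{SW} Sherman, M. and Weinkove, B. {\em Interior derivative estimates for the K\"ahler-Ricci flow}, Pacific J. Math. 257 (2012).
\bibitem{So} Song, J. {\em Some Type I solutions of Ricci flow with rotational symmetry}, arXiv:1203.2688.
\bibitem{ST} Song, J. and Tian, G. {\em The K\"ahler-Ricci flow through singularities}, Invent. Math. 207 (2017).
\bibitem{SZ} Sun, S. and Zhang, J. {\em K\"ahler-Ricci shrinkers and Fano fibrations}, preprint, 2024.
\bibitem{TZZZ} Tian, G., Zhang, S., Zhang, Z. and Zhu, X. {\em Perelman's entropy and K\"ahler-Ricci flow on a Fano manifold}, Trans. Amer. Math. Soc. 365 (2013).
\bibitem{Wa} Wang, Y. {\em Small perturbation solutions for parabolic equations}, Indiana Univ. Math. J. 62 (2013).
\bibitem{WZ} Wondo, H. and Zhang, Z. {\em Independence of singularity type for numerically effective K\"ahler-Ricci flows}, arXiv:2308.12527.
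\bibitem{XZ1} Xu, T. and Zhang, Z. {\em Finite time Type I singularities of the K\"ahler Ricci flow}, arXiv:2608.17458.
\bibitem{XZ2} Xu, T. and Zhang, Z. {\em Collapsed finite time singularities of the K\"ahler-Ricci flow on complex surfaces are of Type I}, arXiv:2609.18834.
\end{thebibliography}
\end{document}
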